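# Persistence of Antiferromagnetism at Finite Doping in the Square-Lattice $t$-$J$ Model with Weak Exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the staggered magnetization $M$ of the doped square-lattice $t$-$J$ model without a mean-field or random-phase approximation. For all sufficiently small $J/t>0$, we prove that the model phase separates up to a doping $\delta_c\sim(BJ/2\pi t)^{1/2}$, where $B\approx1.169$. Consequently $M(\delta)\ge M(0)(1-\delta/\delta_c)>0$ for every $\delta<\delta_c$. As $J/t$ and $\delta$ tend to zero, this bound becomes an equality and $M$ tends to zero beyond $\delta_c$.

PACS numbers: 71.10.Fd, 75.10.Jm, 75.50.Ee

---

The parent compounds of the copper oxide superconductors have antiferromagnetic long-range order (AFLRO), which a few percent of holes destroy. The $t$-$J$ model [1] is the simplest description of the competition between hole motion and spin exchange in these materials. A basic question is how much doping the AFLRO of this model can sustain, or whether it can sustain any.

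Feng, Song, and Huang [2] treated holons at the Hartree-Fock level and spinons in the random-phase approximation, and estimated a critical doping of 5% at $t/J=5$. Other self-consistent calculations at this coupling give about 3% to 8% [3]. These treatments assume a uniform state. Visscher, Ioffe and Larkin, and Emery, Kivelson, and Lin [4] argued instead that for $J\ll t$ the holes collect in a Nagaoka ferromagnet [5], leaving an undoped antiferromagnet. The value of $\delta_c$ derived below is the one this picture predicts, and the associated surface energy was discussed in Ref. [6]. These arguments compare selected trial states. Numerical studies have variously favored phase separation at all $J/t$, separation only at large $J/t$, and stripes [7]. The distinction matters, since antiphase stripes of any period remove the order at $(\pi,\pi)$.

Rigorously, segregation is known for the Falicov-Kimball model [8], and separation from the undoped insulator is excluded at $J=0$ [9]. AFLRO at half-filling was proved only recently [10,11]. Our aim is to prove phase separation, and hence AFLRO at finite doping, for the full $t$-$J$ model at small fixed $J/t$.

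We consider, without doubly occupied sites,
$$H=-t\sum_{\langle xy\rangle\sigma}(C^\dagger_{x\sigma}C_{y\sigma}+{\rm h.c.})+J\sum_{\langle xy\rangle}{\bf S}_x\cdot{\bf S}_y-h\sum_x(-1)^xS^z_x. \tag{1}$$
Let $e(\delta,h)$ be the thermodynamic ground-state energy per site at hole density $\delta$. Put $M(\delta)=-\partial_he(\delta,0^+)$, $M_0=M(0)$, and $B=\frac12-e(0,0)/J$. The half-filled model has AFLRO [10], which implies $M_0>0$ [12]. By a ground state we mean a translation-invariant state of minimal energy density at the given doping.

We shall show that there is $j_0>0$ such that, for $0<J/t<j_0$, the function $e(\delta,0)$ is exactly affine on a maximal interval $[0,\delta_c]$, with
$$\delta_c=(1+o(1))\,(BJ/2\pi t)^{1/2}\qquad(J/t\to0). \tag{2}$$
On this interval
$$M(\delta)\ge M_0(1-\delta/\delta_c), \tag{3}$$
and in every ground state, for squares of every size,
$${\rm Prob}(\text{the square contains no hole})\ge1-(1+o(1))\,\delta/\delta_c. \tag{4}$$
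Moreover, as $J/t$ and $\delta$ tend to zero in any manner,
$$M(\delta)=M_0\,(1-\delta/\delta_c)_++o(1). \tag{5}$$

The proof first compares the holes with free fermions in a classical spin texture, and obtains a lower bound with a positive interface energy, Eq. (25). That bound has a small error per hole, so it cannot alone exclude very wide stripes. We therefore apply it only near interfaces, and handle the bulk by joining it to an exact ground state, Eq. (35).

Set $t=1$. Let $n_x$ be the *hole* number, $N=\sum n_x$, and let $b_{x\sigma}=(-1)^xC^\dagger_{x\sigma}$ fill a hole with spin $\sigma$. Up to site-dependent phases, the holes may be regarded as fermions and the spins as commuting objects. Let $U_\pi$ permute the contents of sites, with the fermionic sign for holes. Then $H=K+V-4N+{\rm const}$, where for bonds $e=xy$
$$K=\sum_eD_e^2,\qquad D_e=\frac{1-U_e}{\sqrt2}\,1(e\text{ contains a hole}),\qquad D_e^2=n_x+n_y-\sum_\sigma(b^\dagger_{x\sigma}b_{y\sigma}+{\rm h.c.}). \tag{6}$$
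The spin part $V$ is normalized to have minimal density zero at half-filling. On a ferromagnet its density is $p_h=J/2-e(0,h)$, so $p_0=BJ$. Inserting any state of the occupied sites of a set $A$ into a half-filled ground state gives
$$V_A\ge-C(J+h)(|\partial A|+N_A). \tag{7}$$
Let $E(\delta,h)$ be the minimal density of $K+V$, which is convex in $\delta$, and let $E(\delta)=E(\delta,0)$. The trial state of Ref. [4] gives
$$E(\delta)\le G(\delta,p_0)+o(\delta^2+J),\qquad G(\delta,p)=\inf_{0<v\le1}(2\pi\delta^2/v+pv). \tag{8}$$

We fix a small $\epsilon$ and a reference density $\rho\to0$, with $0\le J,h\le C\rho^2$. Put $r=\rho^{-1/2}$, $\mu=4\pi\rho$, $p=2\pi\rho^2$, and
$$\ell_0=\epsilon\sqrt r,\qquad\ell=\epsilon^{-10}\sqrt r,\qquad\ell_1=\ell^{7/4},\qquad L=\epsilon^{-20}r,\qquad L_1=\epsilon^{-35}r. \tag{9}$$
Lengths are suitably rounded, and distances use the maximum norm. The constants $C,c>0$ are independent of $\epsilon$ and $\rho$, while $o(1)$ refers to $\rho\to0$ at fixed $\epsilon$. We work in a box whose size is sent to infinity first, and omit its boundary terms. States have even fermion parity symmetry, and mixed states are purified.

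We first express spin correlations near a hole through $K$. In a $3\times3$ square containing a hole, a vector annihilated by all $D_e$ has exactly one hole and is permutation invariant. Indeed, two holes could be moved onto one bond, where $U_e=-1$, while the one-hole configurations of given $S^z$ are connected by hopping [5]. Hence, for permutations $\pi$ of the square,
$$(1-U_\pi)\,1(\text{hole in the square})=\sum_{e\subset{\rm square}}O_eD_e, \tag{10}$$
with bounded, spin-rotation-invariant $O_e$ acting in the square.

A hole at $u$ can be interchanged with the content of $v$, restoring all other sites, in $C|u-v|$ moves along an L-shaped path. The hole travels to $v$, returns carrying that content, and travels to $v$ again. Each move permutes at most three consecutive sites, one of which holds the hole. If $\Pi_i$ are the successive images of a diagonal projector fixing the hole, then $\Pi_i\psi-U_{\pi_i}\Pi_{i-1}\psi=\Pi_i(1-U_{\pi_i})\psi$. Telescoping and the Schwarz inequality, as in the canonical path method [13], give
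$$\|(1-U_{uv})1(\text{hole at }u\text{ or }v)\psi\|^2\le C|u-v|\sum_{e\text{ near the path}}\|D_e\psi\|^2. \tag{11}$$

We also need a refinement. Fix a spin axis and a square of side $O(\ell)$ containing all paths, and let $m$ count its down spins. Put $\zeta_e=\min\{1,\,m/\ell_0+1(\text{down spin within distance 3 of }e)\}$. For the singlet projector $P_{uv}$, any fixed $z=O(\ell)$, and $x,u$ in the square,
$$\sum_{x,u}\|P_{u,x+z}\,n_x\psi\|^2\le C\ell^4\sum_e\langle D_e\zeta_eD_e\rangle. \tag{12}$$
To see this, exchange opposite spins at $u$ and $v=x+z$ by the three interchanges $x\to u\to v\to x$. A given move is used by at most $C\ell^3$ pairs $(x,u)$. During each move, the down spin either takes part in it or lies within distance 2 of $x$, $u$, or $v$. For a given configuration, the latter happens for at most $Cm\ell^2$ of these pairs. Equation (10) and the path length $O(\ell)$ then give (12).

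Next we introduce a classical spin texture by a weak measurement near a region $Z$. The estimates will be used only where every hole lies well inside $Z$. Let $\varphi_i$, $i\in\ell\mathbb Z^2$, be the bilinear tent functions with $\sum_i\varphi_i=1$. Let $\bar{\boldsymbol\sigma}_i$ and $f_i$ be the averages of ${\boldsymbol\sigma}_u=2{\bf S}_u$ and $1-n_u$ with weights $\varphi_i(u)/\ell^2$. Prepare Gaussian pointers ${\bf y}_i$ of variance $\ell^{-2}$, with momenta ${\boldsymbol\pi}_i$. Apply $\exp(-i\sum_i\pi_i^a\bar\sigma_i^a)$ for $a=1,2,3$ in turn, and read the ${\bf y}_i$. Expectations below include the average over outcomes.

After this average, the operation is a sequence of centered Gaussian spin rotations with angles of order $\ell^{-1}$ and gradients of order $\ell^{-2}$. It therefore costs at most $C\ell^{-4}=C\epsilon^{40}\rho$ per hole and $o(\rho^2)$ per site in the measured region.

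In the Heisenberg picture, ${\bf y}_i-\bar{\boldsymbol\sigma}_i$ is the initial pointer coordinate plus an operator bounded by $C\ell^{-2}\sum_{i'\text{ near }i}|{\boldsymbol\pi}_{i'}|$. On an occupied site $v$, the operator $f_i-\bar{\boldsymbol\sigma}_i\cdot{\boldsymbol\sigma}_v$ is the average of $4P_{uv}$, up to $O(\ell^{-2})$. Also $(f_i-{\bf y}_i\cdot{\boldsymbol\sigma}_v)^2\ge f_i^2n_{v\downarrow}$, where $n_{v\downarrow}$ projects on a spin opposite to ${\bf s}_i={\bf y}_i/|{\bf y}_i|$. Thus, in the measured state,
$$\langle n_xn_{v\downarrow}1(f_i\ge\tfrac14)\rangle\le C\ell^{-2}\sum_u\varphi_i(u)\langle n_xP_{uv}\rangle+C\ell^{-2}\langle n_x\rangle. \tag{13}$$
If $f_i<1/4$, there are $c\ell^2$ adjacent pairs of holes near $i$. In that case the number of nearby holes is at most $C$ times the local part of $K$.

Let ${\bf s}(x)=\sum_i\varphi_i(x){\bf s}_i$ define the local axis, chosen arbitrarily where it vanishes. Let $\theta_x$ be the diameter of the set of ${\bf s}_i$ within $5\ell$ of $x$, and let $Y$ be the set of spins pointing down along their local axes. We decompose vectors according to $Y$ without measuring it.

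Call $x\in Z$ *regular* if, within distance $200\ell$, there are at most $\ell^{1/2}$ points of $Y$ and the ${\bf s}_i$ differ by at most $\ell^{-3/4}$. Let $T$ be the set of regular sites. Let $\mathcal C_e$ project on the event that $e$ is within $\ell$ of $T$ and has no point of $Y$ within distance 3. Summing over the two forward bonds at $x$, define
$$k_x=\sum_e\langle D_e^2\rangle,\qquad g^0_x=\sum_e\langle D_e(1-\mathcal C_e)D_e\rangle,\qquad g_x=g_x^0+\ell^{-4}\langle n_x\rangle. \tag{14}$$

From now on expectation signs are usually omitted. We write $A\preceq A'$ if, for all deterministic weights $\omega\ge0$,
$$\sum\omega A\le\sum\bar\omega\,[A'+o(1)(k+\rho n)],$$
where $\bar\omega_x$ is the maximum of $\omega$ within $C\ell$ of $x$.

Changing an axis by an angle $\theta$ gives $n_\downarrow\le2n'_\downarrow+C\theta^2$. For nearby axes and windows within $50\ell$, this implies $\|\mathcal C_e\zeta_e\mathcal C_e\|=o(1)$, and so $\langle D_e\zeta_eD_e\rangle\preceq Cg$. In addition, $n_\downarrow+n'_\downarrow\ge c\theta^2$ on an occupied site. Equations (12) and (13) therefore give, for $|z|,|z'|\le\ell$,
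$$\ell^{-2}n_{x+z}(\theta_x^2+n_{x+z',\downarrow})\preceq Cg,\qquad\ell_1^{-2}n_{x+z}1(x\notin T)\preceq C(k+\rho n). \tag{15}$$
The second bound uses the same argument at distance $200\ell$, with $\zeta_e\le1$ and Markov's inequality.

We now construct a hole wave function. Put $\Phi(u)=(b_{u\uparrow}\psi,b_{u\downarrow}\psi)$. Let $Q=(1+\hat{\bf s}\cdot{\boldsymbol\tau})/2$, with ${\boldsymbol\tau}$ the conjugate Pauli matrices, select the component that fills the hole along the local axis. Define
$$F(x)=\tilde Q(x)\sum_u\kappa(x-u)Q(u)\Phi(u),\qquad\tilde Q=\min(1,2|{\bf s}|)\,Q, \tag{16}$$
where $\kappa$ is the normalized bilinear tent of half-width $\ell_0$. Note that $|\nabla\tilde Q|\le C\theta/\ell$, where $\nabla$ denotes forward differences.

For fixed $Y$, the operators filling holes along the local axes are canonical fermions. So for every outcome and every $Y$, the conditional one-body density matrix formed from $F$ obeys the Pauli bound $0\le\Gamma\le Q$. We claim that
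$$1_T|Q\nabla F|^2\preceq k-g^0,\qquad1_T|\nabla F|^2\preceq k+Cg, \tag{17a}$$
$$|\nabla F|^2\preceq(1+\epsilon^2)k+C\epsilon^{-24}g, \tag{17b}$$
$$r^{-1}|Q\Phi(x+z)-Q\Phi(x)|^2\preceq C(\epsilon^2k+\epsilon^{-20}g)\qquad(|z|\le20\ell_0). \tag{17c}$$

The term of $\nabla F$ containing $\nabla\tilde Q$ has squared norm $\preceq Cg$ by (15). On $T$, its $Q$ component carries a further factor $\theta=o(1)$.

In the other term, replace $Q(x)Q(u)$ by $Q(x)$. The error at $u$ is $O(\theta)$ times a vector with $u\in Y$. Its total squared contribution is $\preceq C(\ell/\ell_0)^2g$. On $T$ it has the further factor $\ell^{1/2}/\ell_0^2$, by the Schwarz inequality over the contributing sites.

Write $b_u$ for $b_{u\uparrow}$ with the axis at $x$, and put $A_{uv}=(b_v-b_u)1(\text{no down spin at }u,v)$. What remains is an average, with weights $O(\ell_0^{-2})$, over straight segments $[u,v]$ of length $\ell_0$, of
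$$\frac1{\ell_0}\Big[\sum_{e\subset[u,v]}A_e+\Big(A_{uv}-\sum_{e\subset[u,v]}A_e\Big)+(b_vn_{u\downarrow}-b_un_{v\downarrow})\Big]\psi. \tag{18}$$
All these operators preserve the positions of down spins.

The second term vanishes unless the segment contains a down spin, and such segments have total weight at most $\min(1,Cm/\ell_0)$. Applying (11) in each sector of $m$ shows that its square is $\preceq Cg$. On $T$ it is $\preceq o(1)k$. The square of the third term is $\preceq C(\ell/\ell_0)^2g$ by (15), again with a further factor $o(1)$ on $T$.

The first term is an average of vectors $A_e\psi$, and $A_e$ is a contraction times $D_e$. On $T$, up to $O(\theta)$, this contraction may be taken to commute with $Y$. Bonds near $Y$ then have weight $o(1)$, and on the other bonds only $\mathcal C_eD_e\psi$ contributes. This proves (17a) and (17b).

Equation (17c) follows from the same change of axis, (11), and (15). It also bounds $r^{-1}|F-Q\Phi|^2$. In particular, $|F|^2$ and the conditional hole density differ in expected $\ell^1$ norm by $o(1)\sum(k/\rho+n)$.

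A spin texture produces a fictitious magnetic field for the holes [14]. We therefore need the following bound, for a bounded open set $\Omega\subset\mathbb R^2$, a bounded real vector potential ${\bf a}$, Dirichlet conditions, and $0\le\Gamma\le1$:
$${\rm Tr}\,[(-i\nabla-{\bf a})^2-\mu]\,\Gamma\ge-\frac{\mu^2}{8\pi}|\Omega|=-p|\Omega|. \tag{19}$$
For zero field this is the Berezin-Li-Yau inequality, and for constant field it is due to Erdős, Loss, and Vougalter [15]. We include a proof for arbitrary fields, through a trace identity in the spirit of Ref. [16].

Let $X,X'$ be Hermitian matrices with eigenvalues $x_j,y_l$ and eigenvectors $e_j,e'_l$. For a projector $P$, put $I_{jl}=\langle e_j|e'_l\rangle$ and $P_{jl}=\langle e_j|P|e'_l\rangle$. Since $P^2=P$,
$${\rm Tr}\,P(X+X')=\sum_{jl}\big[2(x_{j+}+y_{l+})\,{\rm Re}\,\bar I_{jl}P_{jl}-(|x_j|+|y_l|)|P_{jl}|^2\big]\le\sum_{jl}\frac{(x_{j+}+y_{l+})^2}{|x_j|+|y_l|}|I_{jl}|^2. \tag{20}$$
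Given Hermitian $n\times n$ matrices $A_1,A_2$, set $\mathcal D=q-A_1-iA_2$ with $q=q_1+iq_2$. Take $X=\mu-\mathcal D^\dagger\mathcal D$, $X'=\mu-\mathcal D\mathcal D^\dagger$, and $u(s)=\mu^2-(\mu-s)_+^2$.

The fraction in (20) is the divided difference of $u$ at $\mu-x_j$ and $\mu-y_l$. Differentiating in the singular-value basis of $\mathcal D$ shows that the right side of (20) equals $\partial_{\bar q}{\rm Tr}[\mathcal D^{-1}u(\mathcal D\mathcal D^\dagger)]$. This trace has no poles, because $u(0)=0$, and behaves as $n\mu^2/q$ at infinity. By Stokes' theorem,
$$\int d^2q\,{\rm Tr}\Big(\mu-\sum_a(q_a-A_a)^2\Big)_+\le\frac{\pi n\mu^2}2. \tag{21}$$

Now let $A_a$ be the compression of $-i\partial_a-a_a$ to the Dirichlet modes of $-\nabla^2$ below $\Lambda^2$. By Weyl's law, $n\sim|\Omega|\Lambda^2/4\pi$. For $\phi\in C_c^\infty(\Omega)$ we have $(-\nabla^2-|q|^2)^2e^{i{\bf q}\cdot x}\phi=O(\Lambda^2)$ when $|q|\le\Lambda$. Hence, for $|q|\le(1-\gamma)\Lambda$, the function $e^{i{\bf q}\cdot x}\phi$ lies in this subspace up to an error vanishing in $H^1$.

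For any finite orthonormal family of such $\phi_j$, the integrand in (21) is thus at least $\sum_j(\mu-\|(-i\nabla-{\bf a})\phi_j\|^2)-o(1)$ on that disk. Letting $\Lambda\to\infty$ and then $\gamma\to0$ proves (19).

To apply (19), divide the lattice into a bounded inner region $I$, a strip $S$, and an outer region $O$. Let $\alpha^2+\beta^2=1$, with gradients $O(1/r)$, $\alpha=0$ near $I$, and $\alpha=1$ near $O$. Fix the outcome and $Y$. Let $f_0$ equal $F$ on $O$ and have density matrix at most $\alpha^2Q'$, for some field $Q'$ of rank-one projectors equal to $Q$ on $O$. Put
$$\mathcal N=\sum\big(|\nabla f_0|^2+\ell_1^{-2}1_{T^c}|f_0|^2+\rho|f_0|^2\big)+p|T\cup S|.$$
We shall show that
$$\sum\big(1_T|Q'\nabla f_0|^2-\mu|f_0|^2+p\alpha^21_{T\cup S}\big)\ge-R-o(\mathcal N), \tag{22a}$$
$$\sum\big(1_T|\nabla f_0|^2-\mu|f_0|^2+p\alpha^21_T\big)\ge\mathcal E-o(\mathcal N), \tag{22b}$$
with $\mathcal E\ge0$ defined below. In general $R=p|S|$. If $Q'$ is constant within $10\ell_1$ of the support of $\beta$, we may instead take $R=C\rho\sum|\nabla\beta|^2$.

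Let $\Omega$ consist of the sites $x$ such that, for some unit spinor $z$, the average of $|(1-1_TQ')z|^2$ within $4\ell_1$ of $x$ is at most a small number $\eta$. Then $|\Omega\setminus T|\le C\eta|T|$.

On such a square centered outside $\Omega$, apply the opposite inequality to the mean of $f_0$. Since $Q'f_0=f_0$, Poincaré's inequality bounds $\sum|f_0|^2$ there by $C\eta^{-1}\sum(\ell_1^2|\nabla f_0|^2+1_{T^c}|f_0|^2)$. In two dimensions, the squared difference of the means on concentric squares with side ratio $2^j$ is at most $Cj\sum|\nabla f_0|^2$. Centering these squares on a maximal $2^j\ell_1$-separated subset of $\Omega^c$, we obtain
$$\sum_{{\rm dist}(x,\Omega^c)\le2^j\ell_1}|f_0|^2\le C\eta^{-1}j\,4^j\ell_1^2\,\mathcal N. \tag{23}$$

Let $\chi$ vanish within $4\ell_1$ of $\Omega^c$ and rise to 1 by increments proportional to $1/j$ across the dyadic shells $j\le j_1$. This is an enlargement of obstacles [17]. By (23), $\sum|\nabla\chi|^2|f_0|^2\le C\mathcal N/(\eta\log j_1)$. Since $\rho\ell_1^2\to0$, we can let $\eta\to0$ and $j_1\to\infty$ slowly, so that replacing $f_0$ by $f=\chi f_0$ costs only $o(\mathcal N)$.

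Pass to the continuum by setting $\bar f(x)=\sum_u\kappa_1(x-u)f(u)$. In each coordinate, $\kappa_1$ is the convolution of normalized boxes of lengths $1,\ell_1,\ell_1$. This map is a contraction, and $\nabla\bar f$ is an average of $\nabla f$.

Near the support of $\bar f$, the average $\bar Q$ of $1_TQ'$ is within $C\sqrt\eta$ of a rank-one projector. Its top spectral projector $Q_1$ satisfies $|\nabla Q_1|\le C\sqrt\eta/\ell_1$. From $1-Q_1\le2(1-\bar Q)$ and Poincaré's inequality, $\|(1-Q_1)\bar f\|^2\le C\ell_1^2\mathcal N$. The Schwarz inequality now gives
$$\|\nabla\bar f\|\le\|1_T\nabla f\|+C\sqrt{\eta\mathcal N},\qquad\|Q_1\nabla(Q_1\bar f)\|\le\|1_TQ'\nabla f\|+C\sqrt{\eta\mathcal N},$$
while the squared norm lost is $O(\ell_1^2\mathcal N)$.

The line bundle $Q_1$ is trivial on a planar region, so (19) applies to $Q_1\bar f$. This gives (22a) with $R=p|S|$. If $Q'$ is constant near the support of $\beta$, first add $\bar\beta P_F\bar\beta$ to the density matrix, where $\bar\beta=\kappa_1*\beta$ and $P_F$ is the Fermi sea with that spin. The sum is at most $\kappa_1*\alpha^2+\bar\beta^2\le1$. The added energy is $\int(-p\bar\beta^2+\rho|\nabla\bar\beta|^2)$, which gives the second form of $R$.

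For (22b), let $\Gamma$ be the density matrix of $f$, let $\Gamma'=\alpha^2Q'1_\Omega-\Gamma\ge0$, and let $\xi({\bf k})=\min({\bf k}^2,2\mu)-\mu$. Define
$$\mathcal E={\rm Tr}\,\xi_+\Gamma+{\rm Tr}\,\xi_-\Gamma'={\rm Tr}\,\xi\Gamma+p\sum\alpha^21_\Omega.$$
Momenta above $\gamma/\ell_1$ carry weight $O(\ell_1^2\mathcal N/\gamma^2)$, and smoothing changes the others by a factor $1-O(\gamma^2)$. Hence ${\rm Tr}\,\xi\Gamma\le\|\nabla\bar f\|^2-\mu\|f\|^2+o(\mathcal N)$, proving (22b).

The quantity $\mathcal E$ controls both the density and the interfaces. For fixed small $\gamma$ and $|z|\le cr$,
$$\sum_O\big(|n-\rho1_\Omega|-\gamma\rho1_\Omega\big)_+\le C\gamma^{-3}\mathcal E/\mu, \tag{24a}$$
$$\#\{x:\ x,x+z\in O,\ x\in\Omega,\ x+z\notin\Omega\}\le C\mathcal E/p. \tag{24b}$$
Here $n$ is the conditional hole density, and we omit the error, already estimated, from replacing it by $|f|^2$.

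To prove these, let $P_\pm$ project on ${\bf k}^2\le(1\pm\gamma)\mu$. For $A\subset\Omega\cap O$ we have $(1-\gamma)\rho|A|={\rm Tr}\,1_A(\Gamma+\Gamma')P_-$. The Schwarz inequality in Hilbert-Schmidt norm gives
$$\sqrt{(1-\gamma)\rho|A|}\le\|1_Af\|+\sqrt{\mathcal E/\gamma\mu}.$$
Thus at most $C\mathcal E/\gamma^3p$ sites of $\Omega\cap O$ have $|f|^2<(1-3\gamma)\rho$. On the other hand, $\Gamma\le Q'$ gives $|P_+f|^2\le(1+\gamma)\rho$ and $|\nabla P_+f|^2\le C\rho\mu$ pointwise, while $\|(1-P_+)f\|^2\le\mathcal E/\gamma\mu$. Both claims follow after rescaling $\gamma$, since $f=0$ outside $\Omega$.

Combining (17a), (22b), and a fixed multiple of (22a), we obtain the main lower bound,
$$\mathcal E+\sum_Og\le C\Big[\sum_O(k-\mu n+p1_T+\ell^{-4}n)+\sum_S(1_T|\nabla f_0|^2-\mu|f_0|^2+p\alpha^2)+R\Big]+o(\mathcal N). \tag{25}$$
Layers of width $O(\ell)$ at $\partial O$ are omitted. They contribute only to the $o(1)$ terms when we average over the position of the strip.

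The term $p1_T$ is supplied by the spin energy. In a square of side $\ell$, for any axis, $(V_\square-p_h\ell^2)^2\le C\rho^4\ell^2(m+N_\square+1)$. Use this on the range of the projector $1(\square\text{ meets }T)$, and use (7) on its complement. Summing over squares in $Z$ and applying (7) outside $Z$ gives, for the regions $A$ used below,
$$V_A\ge p_h|T\cap A|-o(\rho^2|Z|+\rho N_A)-C\rho^2\ell|\partial A|. \tag{26}$$

Take $O=Z$ to be the whole box and $\rho=\max(\delta,\sqrt{p_h/2\pi})$. Since $\epsilon$ is arbitrary, (25) and (26) give
$$E(\delta,h)\ge G(\delta,p_h)-o(\delta^2+J+h). \tag{27}$$

We turn to exact phase separation. Set $h=0$ and choose $\rho$ so that $p=BJ$. Let $\mu_c=\inf_\delta E(\delta)/\delta$ and $\delta_1=(1-\epsilon^2)\rho$. Let $\mu'\delta-P$ be a supporting line of $E$ at $\delta_1$, and put $\lambda=\mu'-\mu_c\ge0$. We must show that $\lambda=0$.

Equations (8) and (27) imply $\mu'\le(1+o(1))\mu$ and $P=o(p)$. Also $0\le P\le\lambda\delta_1$. Writing $X_\nu=K+V-\nu N$, both $X_{\mu_c}$ and $X_{\mu'}+P\times\text{volume}$ are nonnegative.

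We use two states. The first, $\psi'$, is a ground state at doping $\delta_1$. By (24a) with $\gamma=\epsilon^3$, (25), and (26), after the spin measurement it has $g\le C\epsilon^{40}p$ and $V\ge(1-3\epsilon^2)p$ per site on average. Its mean kinetic density therefore satisfies $k'-\mu'\delta_1\le-(1-C\epsilon^2)p$.

The second, $\psi$, is a ground state of positive doping with $X_{\mu_c}\le q_0\mu N$, where $q_0<\epsilon^{40}$ is an arbitrary negative power of 2. Such states exist at sufficiently small doping. We surround its box by undoped antiferromagnet.

We locate the interfaces of $\psi$ by measuring the density. For each *block* $j$ of side $L$, let $\nu_j=\sum v_j(x)n_x$ and $\bar\nu=\rho\sum v_j$. Here $\sqrt{v_j}$ falls linearly from 1 on the block to 0 at distance $L$. Use four functions of $\nu_j$, with bounded derivatives and squares summing to 1, as Kraus operators. They are supported respectively on
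$$\nu_j<1,\qquad\tfrac12<\nu_j<\tfrac34\bar\nu,\qquad\tfrac12\bar\nu<\nu_j<2\bar\nu,\qquad\nu_j>\tfrac32\bar\nu.$$
The outcomes are called *empty*, *low*, *normal*, and *crowded*. These measurements commute with each other and with $V$. Even when blocks are read adaptively, the energy cost is at most
$$CL^{-2}\Big\langle\sum_{j\text{ within }3L\text{ of a read block}}\min(\nu_j,3\bar\nu)\Big\rangle. \tag{28}$$
Indeed, each hopping amplitude is multiplied by the Hellinger affinity of the outcome distributions of its two hole configurations. These distributions agree until a block affected by the hop is read. After that, the loss of affinity is at most $C\sum_j|\nabla v_j|^21(\frac13\le\nu_j\le3\bar\nu)$. Summing over holes with $|\nabla v_j|^2\le CL^{-2}(v_j+L^{-2})$ gives (28).

Let ${\rm Per}$ be the length of the boundary between normal and other blocks. For blocks well inside $O$, (24) implies
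$$\sum_{\rm crowded}\nu_j\le C\frac{\mathcal E}\mu,\qquad\sum_{\text{not normal}}\nu_j+\rho L\,{\rm Per}+\rho\sum_{\rm normal}|j\setminus T|\le C\frac Lr\frac{\mathcal E}\mu. \tag{29}$$
To verify this, let $j^+$ be the $5\times5$ blocks around $j$, and put $o_j=\min(|j^+\cap\Omega|,|j^+\setminus\Omega|)$. Let $e_j$ be the part of (24a) in $j^+$, with $\gamma=0.01$. The first bound follows from $\nu_j\le1.01\bar\nu+e_j$.

Any two sites of $j^+$ are joined by $CL/r$ steps of length at most $cr$, so (24b) gives $\sum o_j\le C(L/r)\mathcal E/p$. If $\rho o_j+e_j\ge c\rho L^2$, the contribution of $j$ to the second bound is at most $C(\rho o_j+e_j)$. Otherwise $j^+$ lies almost entirely inside or outside $\Omega$. Then $j$ and its neighbors are all normal or all not normal, and the same estimate holds.

Group the blocks into *tiles* of side $L_1$, and fix a small numerical constant $\eta_0\gg\epsilon$. A tile is *open* if it contains a crowded block or more than a fraction $\eta_0$ of non-normal blocks. Otherwise it is *closed*. Open tiles within ten tiles of each other belong to the same cluster.

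For a union $\mathcal U$ of clusters, let $N_*$ be the expected number of holes in $\mathcal U$, plus $\rho$ times the expected area of closed tiles within ten tiles of it. Put $W=\mu N_*r/L_1=\epsilon^{35}\mu N_*$. If $O$ contains the $2L_1$-neighborhood of $\mathcal U$, then
$$\mathcal E\ge c\sqrt{\eta_0}\,W. \tag{30}$$
To see this, consider the $3\times3$ tiles around a tile of $\mathcal U$. If that tile contains a crowded block $j$, then $\rho L_1^2\le C(L_1/L)^2\nu_j$, and $(L_1/L)^2\ll L_1/r$. Otherwise the non-normal area is at least $\eta_0L_1^2$. The isoperimetric inequality then bounds the normal area by $C\eta_0^{-1/2}L_1$ times the local part of ${\rm Per}$. Normal blocks contain at most $C\rho L^2$ holes, and the closed tiles counted in $N_*$ are at most $C$ times as numerous as those adjacent to $\mathcal U$. Summing and using (29) proves (30).

Suppose for a moment that all blocks are read. Let $Z$ consist of the non-empty blocks and their neighbors, so $|Z|\le CL^2N$. Equations (25), (26), and (28) give $\mathcal E\le C\epsilon^{40}\mu N$. By (24a) with $\gamma=\epsilon^3$ and (29), the normal area is at most $(1+C\epsilon^3)N/\rho$. The non-normal area in closed tiles is at most $CL_1{\rm Per}\le C\epsilon^5N/\rho$. Also $N_*\le\epsilon^4N$ for every choice of $\mathcal U$. These facts concern the joint distribution of commuting measurements, so they remain available when only some are performed.

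In the actual construction, we probe each tile independently with probability $1-e^{-q}$. Starting from the probes and from the exterior cluster, we read all tiles within ten tiles of every open tile found. Let $\mathcal U$ be the union of the clusters found. Choose the largest dyadic $q\in[q_0,1]$ with $N_*(q)\ge\epsilon^3qN$, or $q=q_0$ if there is none. Then $q<1$.

A bounded cluster of $v$ tiles is missed with probability $e^{-qv}$ and has at least $\sqrt v$ closed neighbors. Moreover,
$$ve^{-qv}\le C\sum_{q<q'\le1}q'^{-1/2}\sqrt v\,(1-e^{-q'v}),$$
where the sum is dyadic. The missed area is therefore at most $C\rho^{-1}\sum q'^{-1/2}N_*(q')\le C\epsilon^3N/\rho$. Hence
$$\rho\,|\mathcal U^c|\le(1+C\epsilon^3)N. \tag{31}$$
By (28), the reading costs $CL^{-2}(N_*+qN)\le C\epsilon^2W+Cq_0\mu N$.

Now let $Z$ consist of the closed tiles within nine tiles of $\mathcal U$, together with the blocks of $\mathcal U$ that are non-empty or adjacent to a non-empty block. Then $|Z|\le CL^2N_*$, and the spin measurement on $Z$ costs at most $C\epsilon^5W$. We use this measured state below. Terms $O(q_0\mu N)$, whose constants may depend on $\epsilon$, are suppressed until the end.

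To place the strip, let $\Delta(x)$ approximate ${\rm dist}(x,\mathcal U)$ within $L_1/10$, with $|\nabla\Delta|\le C$ and second derivatives $O(1/L_1)$. For a width $w(x)$ and a depth $d$, put $\Xi=(\Delta-d)/w$. Let $I,S,O$ be the regions $\Xi>5$, $|\Xi|\le5$, $\Xi<-5$, rounded to a randomly shifted grid of squares of side $4\ell_0$. Take $\alpha,\beta$ to be smooth functions of $\Xi$ that vary only for $|\Xi|<1$.

We always choose $d$ uniformly in an interval of length $L_1$. A site then belongs to $S$ with probability at most $Cw/L_1$, and a bond crosses $\partial S$ with probability at most $C/L_1$.

A crude cut, with $w=r$, gives preliminary bounds. Replace each hole by an up spin with probability $\alpha^2$, using a beam splitter with an empty mode. This multiplies $\langle b_x^\dagger b_y\rangle$ by $\beta_x\beta_y$. Then fill $O$ with undoped antiferromagnet. The resulting state has $X_{\mu_c}\ge0$, so
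$$\sum_O(k-\mu_cn)+V_O\le X_{\mu_c}(\psi)+C\sum_S(\rho n+p)\le CW. \tag{32}$$
With $d\in[7L_1,8L_1]$, this and (7) give $\sum_Ok\le C\mu N_*$. For all shallower cuts, the $o(1)$ errors above are consequently $o(W)$.

With $d\in[5L_1,6L_1]$ and $f_0=\alpha F$, the strip terms in (25) are at most $CW$ by (17a). Equations (26), (32), and (29) then give, within distance $4.5L_1$ of $\mathcal U$,
$$\sum k\le C\mu N_*,\qquad\sum g\le CW,\qquad p\sum_{\rm normal}|j\setminus T|\le C\epsilon^{-20}W. \tag{33}$$

For the final cut take $d\in[3L_1,4L_1]$. Let $w$ vary smoothly from $r$ on non-normal blocks to $r/\epsilon$ at distance $L$ from them. We turn the texture toward a uniformly random unit vector ${\bf e}$ by the contraction
$$\mathcal M=\cos\phi\pm i\sin\phi\;{\bf m}\cdot{\boldsymbol\tau},\qquad{\bf m}=\frac{{\bf s}+|{\bf s}|{\bf e}}{\max(|{\bf s}+|{\bf s}|{\bf e}|,\epsilon^2)}.$$
The sign is random, and $\phi$ is a smooth function of $\Xi$, equal to $\pi/2$ for $|\Xi|\le2$ and to 0 for $|\Xi|\ge3$. For $|\Xi|\le2$, the spin of $\mathcal MF$ is exactly along ${\bf e}$.

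We have $|\nabla{\bf m}|\le C\theta/\epsilon^2\ell$. Where $|{\bf s}|\ge1/2$, the event $|{\bf m}|<1$ has probability $O(\epsilon^4)$, and the remaining sites are negligible by (15). Averaged over the sign,
$$\mathcal M^\dagger\nabla\mathcal M=O\big(|\nabla\phi|^2+|\nabla\phi|1(|{\bf m}|<1)+|\nabla{\bf m}|\big).$$
Use Young's inequality with parameter $\epsilon^2$, (17b), and the localization identity $\sum|\nabla(\chi f)|^2=\sum\chi_x\chi_y|\nabla f|^2-\sum\chi(\nabla^2\chi)|f|^2$. For $\chi=\alpha$ or $\beta$, and equally with $\mu'$ in place of $\mu$, this gives
$$\sum_S\big(|\nabla(\chi\mathcal MF)|^2-\mu|\chi\mathcal MF|^2\big)\le\sum_S\chi^2(k-\mu n)+\mathcal R,$$
$$\mathcal R=C\sum_S\Big[\frac{n+\rho}{w^2}+\epsilon^2(k+\rho n)+\epsilon^{-24}g\Big]+o(W). \tag{34}$$
The strip lies in closed tiles. There $w<r/\epsilon$ only on a fraction $C\eta_0$ of the blocks, and no block is crowded. Averaging over $d$ and using (33), we find
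$$\mathcal R+p|S\setminus T|+\epsilon^2p|S|\le C(\eta_0+\epsilon)W.$$

We now join $\psi$ on $I$ to $\psi'$ on $O$. Measure the texture of $\psi'$ on the closed tiles near $\mathcal U$, at a cost $C\epsilon^5W$. Form $\mathcal M'F'$ from it with the same ${\bf e}$.

On the sites of either state that are not retained, represent each hole as a spinless fermion carrying a spin along the local axis, and then discard the spins. The annihilators of these fermions act as the operators in $Q\Phi$. Since $\alpha^2+\beta^2=1$, the combination
$$f=\beta\mathcal MF+\alpha\mathcal M'F'$$
is obtained from them by a contraction. It can therefore be completed, by adding empty modes, to canonical fermions on $S$. At each site both terms have the same spin direction, and we fill the remaining sites of $S$ with spins in those directions.

This is a state of the $t$-$J$ model. On $S$ it has hole density $|f|^2$, kinetic energy $\sum|\nabla f|^2$, and $V\le p|S|$. Cross terms between $\psi$ and $\psi'$ vanish by fermion parity.

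One correction is needed at $\partial S$, where $\kappa$ reaches retained sites. Restrict $\kappa$ to $S\times S$, and let $\kappa_*(x)$ be the weight lost at $x$. On each boundary square, add the kernel $\kappa_*(x)\kappa_*(u)/\sum_{\rm square}\kappa_*$. The result is doubly stochastic and $O(\ell_0^{-2})$. Under a unit step of $x$ it changes by $O(1/\ell_0)$ in $\ell^1$, except across sides of squares. The extra gradient energy is thus at most $C/\ell_0$ times the sum, over the boundary layer, of the mean squared differences in (17c).

A bond from a retained site $x$ to $y\in S$ has energy
$$|Q\Phi(x)-f(y)|^2-2\,{\rm Re}\,\langle(1-Q(x))\Phi(x),f(y)\rangle.$$
The last term is bounded by a local average of $C(\theta^2+\ell^{-2})n$. By (15), (17c), and (33), all these edge terms together average to at most $C(r/L_1)(\epsilon^2\mu N_*+\epsilon^{-20}W)\le C\epsilon^2W$. The same estimates, and (34), apply to $\psi'$.

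On $O$, the new state has $X_{\mu'}=-P$ per site, up to the measurement cost and boundary bonds. This is exact in the bulk, because $\psi'$ is a true ground state. Nonnegativity of the total, together with the bound on $k'$, gives
$$X_{\mu',I}(\psi)+P|I|+\sum_S\beta^2(k-\mu'n+p)\ge-C(\eta_0+\epsilon)W. \tag{35}$$

For the remaining part of $\psi$, apply (25) to $f_0=\alpha\mathcal MF$. Now $Q'$ can be taken constant near the support of $\beta$, so $R\le\mathcal R$. Equations (30) and (34) yield
$$\sum_O(k-\mu'n+p1_T)+\sum_S\alpha^2(k-\mu'n+p)\ge\big[c\sqrt{\eta_0}-C(\eta_0+\epsilon)\big]W. \tag{36}$$

Add (35) and (36), and use (26) on $S\cup O$ and the bound on $p|S\setminus T|$. Choose first $\eta_0$, then $\epsilon$, and finally $J$ small enough. Subtracting the measurement costs and restoring the suppressed terms, we obtain for the original state
$$X_{\mu'}(\psi)+P|I|\ge c'W-C_\epsilon q_0\mu N,\qquad c'>0.$$
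But $X_{\mu'}(\psi)\le q_0\mu N-\lambda N$, while (31) gives $P|I|\le\lambda\delta_1|\mathcal U^c|\le\lambda(1-\epsilon^2/2)N$. Therefore
$$\tfrac12\epsilon^2\lambda N+c'W\le C_\epsilon\,q_0\mu N. \tag{37}$$

The choice of $J$ did not depend on $q_0$. Letting $q_0\to0$ gives $\lambda=0$, so $E$ is exactly linear on $[0,\delta_1]$. Since $\epsilon$ can be arbitrarily small, $\delta_c\ge(1-o(1))\rho$. Equation (27) and $\mu_c\le(1+o(1))\mu$ give the opposite bound. This proves (2).

The magnetic properties now follow. Since $e$ is convex in $\delta$, and even and concave in $h$,
$$e(\delta,h)\le(1-\delta/\delta_c)\,e(0,h)+(\delta/\delta_c)\,e(\delta_c,0)\qquad(\delta\le\delta_c).$$
Equality holds at $h=0$, and differentiation gives (3).

Every ground state with $0<\delta\le\delta_c$ qualifies as $\psi$ for every $q_0$, so (37) makes $N_*/N$ arbitrarily small. The number of translates of a fixed square that contain a hole is at most $|\mathcal U^c|+O(N_*)$ on average. Equation (31) then gives (4).

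Thus every such ground state has a hole-free ergodic part with at least the weight in (4). Every translation-invariant ground state of the Heisenberg model has a Bragg peak at $(\pi,\pi)$ [10,11]. The same therefore holds for every doped ground state with $\delta<(1-o(1))\delta_c$.

Finally, concavity in $h$, (8), and (27) give
$$hM(\delta)\le(p_h-p_0)-[G(\delta,p_h)-G(\delta,p_0)]+o(\delta^2+J+h).$$
Here $\partial G/\partial p=\min(1,\delta\sqrt{2\pi/p})$, and $(p_h-p_0)/h\to M_0$ as $h/J\to0$. For $\delta\le2\delta_c$, take $h=\gamma J$, let $J\to0$, and then let $\gamma\to0$. For $\delta>2\delta_c$, take $h=\delta^2$, for which the first two terms cancel. Together with (3), this proves (5).

To summarize, we have treated charge and spin fluctuations of the square-lattice $t$-$J$ model without approximation. For every sufficiently small $J/t$, the holes separate from an undoped antiferromagnet and AFLRO survives for all $\delta<\delta_c\approx0.43\sqrt{J/t}$. The staggered magnetization falls linearly to zero at $\delta_c$ in the weak-exchange limit.

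Two questions remain open. The threshold $j_0$ furnished by the proof is very small, so the result does not decide the value at $t/J=5$ estimated in Ref. [2]. Above $\delta_c$, we have shown that $M$ tends to zero as $J/t$ and $\delta$ do, but not that it vanishes at fixed $J/t$.
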